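\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\wild}{\mathord{?}}

\begin{document}
\title{Shortest Paths Below the $mn$ Barrier, for Almost All Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a sparse graph with $m$ edges, the best known way to find exact distances for $k$ pairs of vertices is essentially to run Dijkstra's algorithm $k$ times. A polynomial improvement for arbitrary pairs would refute the Minimum Weight Cycle Conjecture (MWCC) of Agarwal and Ramachandran.

We show that in every graph this barrier applies only to exceptional pairs. There is a constant $\epsilon>0$ such that, in any directed graph with non-negative real weights, shortest paths between any $k\le m$ sources and any $k$ targets, matched at random, can be found in $\Ot(mk^{1-\epsilon})$ expected time. We also obtain an implicit solution to APSP in sub-$mn$ time. After $\Ot(mn^{1-\epsilon})$ preprocessing, every query is answered exactly, and for every source the average query time is $\Ot(m/n^{\epsilon})$. When $m=O(n)$, the preprocessing is truly subquadratic and the queries are truly sublinear on average.

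Under MWCC the averaging cannot be removed, and the exponent of $k$ cannot be less than $1/2$. We also reverse the first arrow of the $mn$ partial order: 2-SiSP has a sub-$mn$ algorithm if and only if MWC has one.
\end{abstract}

\section{Introduction}

Many path problems on graphs with $n$ vertices and $m$ edges are solved by one shortest path computation per vertex, in $\Ot(mn)$ time.\footnote{$\Ot$ hides factors polylogarithmic in the input size.} Examples are all pairs shortest paths (APSP), minimum weight cycle (MWC), the second simple shortest path (2-SiSP) and Eccentricities. Agarwal and Ramachandran~\cite{AR18} arranged these problems in a partial order under sparsity preserving reductions, with MWC at the bottom and APSP above the others just listed. They conjectured that directed MWC has no \emph{sub-$mn$} algorithm, that is, none running in time $O(m^\alpha n^\beta)$ with $\alpha+\beta<2$. This is MWCC. Lincoln, Vassilevska Williams and Williams~\cite{LVW18} related it to the hardness of weighted clique problems.

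For dense graphs the picture has recently changed. Alman and Vassilevska Williams~\cite{AV26} gave a truly subcubic algorithm for APSP, using a new method for computing selected entries of a thin matrix product (see also~\cite{KL26,CIMY26}). This has no direct bearing on graphs with $m=O(n)$. There, $\Ot(mn)$ is already the size of the distance matrix, up to logarithmic factors.

For such graphs one has to ask about APSP in a form with a small output. Can $k$ distances be found polynomially faster than by $k$ shortest path computations? Can sub-$mn$ preprocessing make a distance query polynomially cheaper than a search of the graph? Faster algorithms are known for approximate distances~\cite{DJVW22,KRV26}, and for most pairs in special graphs such as expanders~\cite{AGJL24}. For exact distances in general graphs we know of no positive answer to either question, even for uniformly random pairs.

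The closest earlier work concerns $A^*$ search with landmarks, introduced by Goldberg and Harrelson~\cite{GH05}. Eden, Indyk and Xu~\cite{EIX22} showed, under assumptions on the uniqueness of shortest paths and on ties, that $L$ random landmarks reduce the average number of unnecessarily scanned vertices to about $n/L$. This alone saves no time in a sparse graph, because each scanned vertex is compared against all $L$ landmarks.

In this paper we answer both questions positively for almost all pairs, in every graph. The comparisons with the landmarks are entries of a single thin matrix product, which is shared by all the searches. The method of~\cite{AV26} provides these entries on demand at a polynomially smaller cost.

\section{Our Contributions}

Let $G=(V,E,w)$ be a directed graph with non-negative real weights and $n\le m$. An undirected edge is treated as two opposite edges. Weights are only added, subtracted and compared. All other operations are on words of $O(\log m)$ bits. We allow randomized algorithms throughout, including in the statement of MWCC.

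\begin{definition}
The input to \emph{$k$-Pairs} is $G$ and two lists of vertices $s_1,\dots,s_k$ and $t_1,\dots,t_k$, with repetitions allowed. The output is $d_G(s_i,t_i)$ for all $i$. In \emph{Shuffled $k$-Pairs} we are also given a uniformly random permutation $\sigma$ of $[k]$, and the output is $d_G(s_i,t_{\sigma(i)})$ for all $i$.
\end{definition}

In the shuffled problem the graph, the weights and both lists are still worst-case.

\subparagraph*{I. Algorithms.} Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\epsilon>0$ for which the following holds. Given $G$ and lists $s_1,\dots,s_k$ and $t_1,\dots,t_k$ with $k\le m$, one can build in $\Ot(mk^{1-\epsilon})$ time a randomized data structure with these properties.
\begin{enumerate}
\item[(i)] On query $(i,j)$ it always returns $d_G(s_i,t_j)$. If this is finite, it can then report a shortest path in $\Ot(1)$ time per edge.
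\item[(ii)] For every $i$, the expected time of query $(i,j)$, averaged over $j\in[k]$, is $\Ot(m/k^{\epsilon})$.
\end{enumerate}
\end{theorem}

Taking both lists to be $V$ gives an implicit solution to APSP.

\begin{theorem}[Implicit APSP]\label{thm:apsp}
After $\Ot(mn^{1-\epsilon})$ preprocessing, every distance query in $G$ can be answered exactly. For every source, the expected query time for a uniformly random target is $\Ot(m/n^{\epsilon})$.
\end{theorem}

By Markov's inequality, each source has at most $n^{1-\epsilon/2}$ targets whose expected query time exceeds $\Ot(m/n^{\epsilon/2})$. Asking the $k$ queries $(i,\sigma(i))$ in Theorem~\ref{thm:main} gives the next result.

\begin{theorem}[Shuffled pairs]\label{thm:shuffle}
For $k\le m$, Shuffled $k$-Pairs can be solved in $\Ot(mk^{1-\epsilon})$ expected time.
\end{theorem}

This covers arbitrary sources whose targets are drawn independently from any one distribution, known or not, because the order of such targets is uniformly random. Theorem~\ref{thm:shuffle} needs no preprocessing. For every fixed $0<\gamma\le1$, a batch of $m^\gamma$ such queries takes truly sublinear amortized time.

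\subparagraph*{II. Conditional Hardness Results.} The averaging is necessary, and there is a limit to what it can gain.

\begin{theorem}\label{thm:hard}
Fix $0<\gamma\le1$ and $\delta>0$, and let $k=\lfloor m^\gamma\rfloor$. Under MWCC, in directed graphs,
\begin{enumerate}
\item[(i)] $k$-Pairs cannot be solved in $O(mk^{1-\delta})$ expected time, and
\item[(ii)] Shuffled $k$-Pairs cannot be solved in $O(mk^{1/2-\delta})$ expected time.
\end{enumerate}
\end{theorem}

Under MWCC, shuffling the targets thus makes the problem polynomially easier (Table~\ref{tab}).

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
{\sc Problem} & {\sc Prior Bound} & {\sc New Bound} & {\sc Under MWCC}\\
\hline\hline
$k$-Pairs & $\Ot(mk)$ & --- & $\ge mk^{1-o(1)}$\\
Shuffled $k$-Pairs & $\Ot(mk)$ & $\Ot(mk^{1-\epsilon})$ & $\ge mk^{1/2-o(1)}$\\
\hline
\end{tabular}
\caption{Exact distances in sparse weighted directed graphs.}\label{tab}
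\end{table}

\subparagraph*{III. The $mn$ Partial Order.} Agarwal and Ramachandran reduced MWC to 2-SiSP in linear time, and asked whether more general reductions could close gaps in their partial order. One gap closes by a short argument.

\begin{theorem}\label{thm:equiv}
In weighted directed graphs, 2-SiSP has a sub-$mn$ algorithm if and only if MWC has one.
\end{theorem}

\noindent{\bf Sources of the techniques.}
Lemma~\ref{lem:private} is a version of the bound in~\cite{EIX22}, proved by symmetry in the manner of~\cite{CS89}. Lemma~\ref{lem:thin} is a form of the result of~\cite{AV26}, based on an identity of Sch\"onhage~\cite{Sch81}. We include its proof because we need online queries and particular parameters. The passage from real weights to inner products uses ideas of Fredman~\cite{Fre76} and Matou\v{s}ek~\cite{Mat91}, as in~\cite{CVX22}. Theorem~\ref{thm:equiv} uses the short and long detours of Roditty and Zwick~\cite{RZ12} and a gadget from~\cite{AR18}.

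We contribute the reduction that makes all the searches share one thin product, for every $k$, and a stopping rule that certifies each answer with no assumption on ties. Matrix product data structures are developed further in~\cite{DS26}, whose full text was not available to us for comparison.

\medskip\noindent{\bf What remains open.}
We do not settle MWCC, and we do not decide whether Diameter is MWCC-hard, which~\cite{AR18} leaves open. Our constant $\epsilon$ is extremely small and we have not tried to optimize it.

\medskip\noindent{\bf Roadmap.}
Section~\ref{sec:alg} presents the algorithm and derives Theorem~\ref{thm:main} from lemmas proved in Sections~\ref{sec:details} and~\ref{sec:ds}. Sections~\ref{sec:sisp} and~\ref{sec:hard} prove Theorems~\ref{thm:equiv} and~\ref{thm:hard}. The Appendix defines the graph problems.

\section{Weighted Directed Graphs: From Distances to a Thin Product}\label{sec:alg}

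\subparagraph*{Constructing $H$.}
Add a new vertex to $G$ and join it in both directions to every vertex, by edges of weight $W=1+\sum_e w(e)$. Replace the incoming edges of each vertex by a balanced binary tree directed towards that vertex. The original weights go on the edges that enter the tree, and the other tree edges have weight 0.

The resulting graph $H$ is strongly connected, has in-degree at most 2, and has $N$ vertices, where $m/2\le N=O(m)$. Finite distances of $G$ are preserved and are less than $W$. Infinite distances become at least $2W$. An edge of $G$ corresponds to $O(\log m)$ edges of $H$.

Next, give each edge $e$ of $H$ the \emph{length} $\ell(e)=(w(e),\rho(e))$, where the $\rho(e)$ are independent and uniform in $\{1,\dots,N^7\}$. Lengths lie in the group $\Gamma=\mathbb R\times\mathbb Z$, ordered lexicographically, and are positive. We write $d(u,v)\in\Gamma$ for the distance under $\ell$. Its first component is the distance under $w$.

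\subparagraph*{Landmarks.}
Draw $z_1,\dots,z_L$ independently and uniformly from the list $t_1,\dots,t_k$. For each $a\in[L]$, compute a shortest path tree $T_a$ directed towards $z_a$, and number it so that ancestor queries take $O(1)$ time. Define
\[
h(s,v)=\max_{a\in[L]}\ \bigl(d(s,z_a)-d(v,z_a)\bigr).
\]
The triangle inequality gives
\begin{equation}\label{eq:h}
h(s,s)=0,\qquad h(s,v)\le h(s,u)+\ell(u,v)\quad\text{for every edge }(u,v).
\end{equation}
An \emph{evaluation} at $(s,v)$ returns an index $a$ attaining the maximum, and hence also $h(s,v)$. A query is answered by the following backward $A^*$ search.

\medskip
\noindent\fbox{\parbox{0.96\textwidth}{
{\sc Search}$(s,t)$
\begin{enumerate}
\item Give $t$ the label $g(t)=0$. The first time any vertex $v$ gets a label, make an evaluation at $(s,v)$ and record the returned index $a(v)$.
\item Among the labeled vertices not yet extracted, extract a vertex $v$ minimizing $g(v)+h(s,v)$.
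\item If $v$ is on the path from $s$ to the root in $T_{a(v)}$, return $g(v)+h(s,v)$.
\item For each edge $(u,v)$, set $g(u)\leftarrow g(v)+\ell(u,v)$ if $u$ is unlabeled or this lowers its label. Go to Step 2.
\end{enumerate}}}
\medskip

Labels are kept in balanced search trees. Each extraction therefore costs $O(\log N)$ time and at most two evaluations.

\begin{lemma}\label{lem:correct}
{\sc Search}$(s,t)$ always returns $d(s,t)$. If it stops at $v$, then the path from $s$ to $v$ in $T_{a(v)}$, followed by the path found from $v$ to $t$, is a shortest path.
\end{lemma}

Call $v$ \emph{private} for $(s,t)$ if $d(s,t)-d(v,t)>h(s,v)$. This says that $t$ would be a strictly better landmark for $v$ than each of $z_1,\dots,z_L$.

\begin{lemma}\label{lem:private}
Fix the lengths and $s$. If $t$ is drawn uniformly from the target list, independently of the landmarks, the expected number of private vertices is at most $N/(L+1)$.
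\end{lemma}

A search may still meet a large set of vertices that tie with $s$ in Step 2. Perturbing the weights does not remove all such ties. For instance, they occur whenever all paths to the targets pass through one vertex. The test in Step 3 stops the search as soon as it meets a tie.

\begin{lemma}\label{lem:stop}
With probability at least $1-18/N^2$ over the lengths, the following holds for all $s$, $t$ and all landmarks: every vertex extracted by {\sc Search}$(s,t)$, except the last, is private.
\end{lemma}

An average search thus makes $O(N/L+1)$ evaluations. At a cost of $L$ each, nothing would be gained. Tabulating all $kN$ evaluations would be too slow as well. The next lemma avoids both costs.

\begin{lemma}\label{lem:maxplus}
There is a constant $c\ge2$ for which the following holds. Let $L\ge2$ be a power of two, let $p,q\ge L^c$, and let $A\in\Gamma^{p\times L}$ and $B\in\Gamma^{q\times L}$. After $\Ot(pq/L)$ preprocessing time, given any $(i,v)$, an index $a$ maximizing $A[i,a]-B[v,a]$ can be found in $\Ot(\sqrt L)$ expected time.
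\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L$ be the largest power of two with $L^c\le\min(k,N)$. Since $k\le m\le2N$, we have $L=\Theta(k^{1/c})$. If $L=1$, then $k=O(1)$ and we run Dijkstra's algorithm from every source.

Otherwise, compute the trees $T_a$ in $\Ot(mL)$ time, and apply Lemma~\ref{lem:maxplus} to
\[
A[i,a]=d(s_i,z_a),\qquad B[v,a]=d(v,z_a).
\]
Both matrices can be read from the trees. The preprocessing time is $\Ot(mL+km/L)=\Ot(mk^{1-1/c})$.

Part (i) follows from Lemma~\ref{lem:correct} and the construction of $H$. For part (ii), fix $i$ and take $j$ uniformly at random. No search extracts more than $N$ vertices. By Lemmas~\ref{lem:private} and~\ref{lem:stop}, the expected number of extractions is therefore at most $N/(L+1)+1+18/N$. Conditioned on everything before it, each evaluation takes $\Ot(\sqrt L)$ expected time. The expected query time is $\Ot(m/\sqrt L)$, and the theorem holds with $\epsilon=1/(2c)$.
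\end{proof}

\section{Weighted Directed Graphs: 2-SiSP to MWC}\label{sec:sisp}

A problem considered here has a sub-$mn$ algorithm exactly when it has an $O(m^{2-\delta})$ time algorithm for some $\delta>0$. Such a bound is itself sub-$mn$, and conversely a graph can be padded so that $n=\Theta(m)$.

\begin{proof}[Proof of Theorem~\ref{thm:equiv}]
In~\cite{AR18}, MWC is reduced in $O(m+n)$ time to one instance of 2-SiSP with $O(n)$ vertices and $O(m+n)$ edges. For the other direction, suppose that MWC takes $O(m^{2-\delta})$ time, with $0<\delta\le1$.

Let $P=(v_0,\dots,v_l)$ be a shortest path from $s$ to $t$, and let $G'$ be $G$ without the edges of $P$. Put $a_i=d_G(s,v_i)$ and $b_j=d_G(v_j,t)$. The weight of a second simple shortest path is
\[
\mathrm{OPT}=\min_{i<j}\ \bigl(a_i+d_{G'}(v_i,v_j)+b_j\bigr).
\]
Indeed, each term is the weight of an $s$-$t$ walk avoiding $(v_i,v_{i+1})$. Conversely, any simple $s$-$t$ path other than $P$ avoids some edge $(v_r,v_{r+1})$. Let $v_j$ be its first vertex on $P$ with $j>r$, and let $v_i$ be its previous vertex on $P$. Then $i<j$, the part between $v_i$ and $v_j$ lies in $G'$, and the other two parts have weights at least $a_i$ and $b_j$.

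Fix an optimal pair $i<j$ and call a simple shortest $v_i$-$v_j$ path in $G'$ the \emph{detour}. Let $K=\lceil m^{\delta/3}\rceil$. We compute two values, each at least OPT.

\emph{(i) Detours with more than $K$ edges.} Sample $O((n/K)\log n)$ vertices. For each sampled $x$, run Dijkstra's algorithm to and from $x$ in $G'$. Using prefix minima, compute the minimum over $i<j$ of $a_i+d_{G'}(v_i,x)+d_{G'}(x,v_j)+b_j$. If the detour is long, then with high probability it contains a sampled vertex and we obtain OPT. This takes $\Ot(mn/K+m)$ time.

\emph{(ii) Detours with at most $K$ edges.} Take copies $V^0,\dots,V^K$ of $V$. For $r<K$, add the edge $(u^r,v^{r+1})$ of weight $w(u,v)$ for each edge $(u,v)$ of $G'$, and the edge $(v^r,v^{r+1})$ of weight 0 for each $v$. Add vertices $y_0,\dots,y_{l-1}$, with edges $(y_i,y_{i-1})$ of weight 0, $(y_i,v_i^0)$ of weight $a_i$, and $(v_j^K,y_{j-1})$ of weight $b_j$. Compute MWC in this graph.

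Every cycle makes one or more passes through the copies, say from $v_{i_r}^0$ to $v_{j_r}^K$ in pass $r$. Cyclically, $i_{r+1}<j_r$. Summing over $r$ shows that $i_r<j_r$ for some $r$, so the cycle has weight at least OPT. A short detour gives a cycle of weight OPT. This step takes $O((Km)^{2-\delta})$ time.

The smaller of the two values is OPT with high probability, and the total time is $\Ot(m^{2-\delta/3})$.
\end{proof}

\section{Conditional Hardness Under MWCC}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The weight of a minimum cycle is $\min_{(u,v)\in E}\,(w(u,v)+d_G(v,u))$. It is therefore determined by the distances of $m$ specified pairs.

(i) Solving these pairs in batches of $k$ would take $O(m^2/k^\delta)$ time, which is sub-$mn$.

(ii) Split the pairs into batches of $r=\lfloor\sqrt k\rfloor$. For one batch, list each source $r$ times and each target $r$ times, and pad both lists to length $k$. A random permutation matches no copy of a given source to a copy of its own target with probability at most $(1-r/k)^r\le e^{-1/4}$. So an expected $O(\log m)$ calls to Shuffled $k$-Pairs answer the whole batch. The total expected time would be $\Ot((m/r)\cdot mk^{1/2-\delta})=\Ot(m^2/k^\delta)$, which is again sub-$mn$.
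\end{proof}

\section{Details of the Search}\label{sec:details}

Fix $s$ and $t$, and let $\mathrm{key}(v)=d(v,t)+h(s,v)$. By~\eqref{eq:h}, the reduced lengths $\ell(u,v)+h(s,u)-h(s,v)$ are non-negative. {\sc Search} is Dijkstra's algorithm on the reversed graph with these lengths. Hence it extracts vertices in non-decreasing order of key, and $g(v)=d(v,t)$ when $v$ is extracted.

The vertex $s$ has key $d(s,t)$ and passes the test in Step 3. Thus the search stops, and every extracted vertex has key at most $d(s,t)$. The private vertices are exactly those with key less than $d(s,t)$.

\begin{proof}[Proof of Lemma~\ref{lem:correct}]
Suppose that the search stops at $v$, and let $z=z_{a(v)}$. Since $v$ is on a shortest path from $s$ to $z$, we have $h(s,v)=d(s,z)-d(v,z)=d(s,v)$. So $\mathrm{key}(v)=d(s,v)+d(v,t)\ge d(s,t)$, and equality holds. The stated path has this length.
\end{proof}

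\begin{proof}[Proof of Lemma~\ref{lem:private}]
Fix $v$. The $L+1$ values $d(s,z)-d(v,z)$, for $z=t,z_1,\dots,z_L$, are independent and identically distributed. At most one of them strictly exceeds all the others. By symmetry the first does so with probability at most $1/(L+1)$. Now sum over $v$.
\end{proof}

For Lemma~\ref{lem:stop} we extend the isolation argument of~\cite{MVV87} to four paths. Call the lengths \emph{generic} if the following hold.
\begin{enumerate}
\item[(G1)] Every pair $u,v$ has a unique shortest path $P_{uv}$.
\item[(G2)] Whenever $d(s,t)+d(x,z)=d(s,z)+d(x,t)$, each edge occurs as many times in $P_{st}$ and $P_{xz}$ together as it does in $P_{sz}$ and $P_{xt}$ together.
\end{enumerate}

\begin{lemma}\label{lem:generic}
The lengths are generic with probability at least $1-18/N^2$.
\end{lemma}

\begin{proof}
Fix an edge $e$, vertices $s,t,x,z$, and all the random values except $\rho=\rho(e)$. For any pair $u,v$,
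\[
d(u,v)=\min\{\alpha,\ \beta+(0,\rho)\},
\]
where $\alpha$ comes from the simple paths avoiding $e$ and $\beta$ from those using $e$. Neither depends on $\rho$, and one may be infinite. At most one value of $\rho$, which we call \emph{critical}, makes the two terms equal. At any other value, $e$ is on every shortest $u$-$v$ path or on none. The first case holds on an initial segment of values.

Consider the pairs $(s,t)$, $(x,z)$, $(s,z)$ and $(x,t)$. They have at most four critical values. The remaining values fall into at most five classes, according to which of the four pairs use $e$. On each class,
\[
d(s,t)+d(x,z)-d(s,z)-d(x,t)=C+(0,\kappa\rho),
\]
where $C$ is constant and $\kappa$ is the difference between the two counts in (G2). If $\kappa\ne0$, this vanishes for at most one $\rho$. Call these values and the critical values \emph{bad}. There are at most nine.

If (G1) fails, some edge lies on one shortest path but not on another with the same ends, so its value is critical for that pair. If (G1) holds and (G2) fails, the offending edge has a bad value. There are at most $2N$ edges and $N^4$ quadruples, so the failure probability is at most $18N^5/N^7$.
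\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stop}]
Suppose that the lengths are generic, and let $x$ be the first extracted vertex that is not private. We show that $x$ passes the test in Step 3. Put $z=z_{a(x)}$. Since $\mathrm{key}(x)=d(s,t)$,
\begin{equation}\label{eq:tie}
d(s,t)+d(x,z)=d(s,z)+d(x,t).
\end{equation}

We claim that $x$ is on $P_{st}$. This is clear if $x=t$. Otherwise let $e=(x,y)$ be the edge that gave $x$ its final label. Then $e$ is the first edge of $P_{xt}$, and $y$ is private because it was extracted before $x$. By (G2), $e$ is on $P_{st}$ or on $P_{xz}$. In the second case it is the first edge of $P_{xz}$, and~\eqref{eq:tie} gives
\begin{align*}
h(s,y)\ \ge\ d(s,z)-d(y,z)&=d(s,z)-d(x,z)+\ell(e)\\
&=d(s,t)-d(x,t)+\ell(e)=d(s,t)-d(y,t).
\end{align*}
This contradicts the privacy of $y$, and the claim follows.

Substituting $d(s,t)=d(s,x)+d(x,t)$ in~\eqref{eq:tie} gives $d(s,z)=d(s,x)+d(x,z)$. By (G1), $x$ is on $P_{sz}$, which is the path from $s$ to the root in $T_{a(x)}$.
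\end{proof}

\section{Details of the Data Structure}\label{sec:ds}

\subsection{Inner Products on Demand}

\begin{lemma}[after~\cite{AV26}]\label{lem:thin}
There is a constant $c_0$ for which the following holds. Let $D\ge2$ and $p,q\ge D^{c_0}$, and let $x_1,\dots,x_p,y_1,\dots,y_q\in\{0,1\}^D$. After $O(pq/D)$ preprocessing time, any inner product $\langle x_i,y_j\rangle$ can be computed in $\Ot(D^{1/10})$ time.
\end{lemma}

\begin{proof}
Let $\mu$ be the least multiple of 60 with $4^\mu\ge D$, and pad the vectors with zeros to length $4^\mu=O(D)$. Put $\tau=\mu/60$ and $\lambda=(9\cdot2^{240}+1)\mu$.

\emph{(i) The identity.} Let $\Sigma=\{1,2,3\}^2$ and $\Omega=\Sigma\cup\{*\}$. There are seven left variables: the \emph{outer} ones $u_1,u_2,u_3$, and the \emph{inner} ones $a_{rs}$ with $r,s\le2$. The right variables are likewise $v_1,v_2,v_3$ and $b_{rs}$. Define
\[
a_{r3}=0,\qquad a_{3s}=-a_{1s}-a_{2s},\qquad b_{3s}=0,\qquad b_{r3}=-b_{r1}-b_{r2},
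\]
and the linear forms
\[
f_{rs}=u_r+a_{rs},\qquad f'_{rs}=v_s+b_{rs},\qquad f_*=-\sum_r u_r,\qquad f'_*=\sum_s v_s.
\]
Since $\sum_r a_{rs}=0$ and $\sum_s b_{rs}=0$, expansion gives Sch\"onhage's identity
\begin{equation}\label{eq:sch}
\sum_{\omega\in\Omega}f_\omega f'_\omega=\sum_{r,s\le2}a_{rs}b_{rs}.
\end{equation}
We write $f_\omega[\xi]$ for the coefficient of the variable $\xi$ in $f_\omega$, and similarly for $f'_\omega$.

\emph{(ii) Encoding.} Divide the $x$'s into \emph{blocks} of $3^{\lambda-\mu}$ vectors, and group the blocks into \emph{bands} of $M=\bigl\lfloor\binom\lambda\mu^{1/2}\bigr\rfloor$ blocks. Do the same for the $y$'s. For large $c_0$, padding to whole bands at most doubles $p$ and $q$. Assign a distinct $\mu$-element set $Q(\alpha,\beta)\subseteq[\lambda]$ to each $(\alpha,\beta)\in[M]^2$.

For a band of $x$'s, define an array $X$ indexed by strings $\xi$ of $\lambda$ left variables. Suppose that the inner letters of $\xi$ occupy exactly the positions $Q(\alpha,\beta)$. Then the outer letters name one of the $3^{\lambda-\mu}$ vectors in block $\alpha$, and the inner letters name one of its $4^\mu$ coordinates. Let $X[\xi]$ be that coordinate. All other entries are 0. For a band of $y$'s, define $Y$ in the same way, using right variables and block $\beta$. For all $\omega\in\Omega^\lambda$, compute
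\[
F[\omega]=\sum_\xi X[\xi]\prod_{l=1}^{\lambda} f_{\omega_l}[\xi_l],\qquad
F'[\omega]=\sum_\zeta Y[\zeta]\prod_{l=1}^{\lambda} f'_{\omega_l}[\zeta_l].
\]
Each band is encoded once. The total time is $O((p+q)\lambda\,70^\lambda)$, which is $O(pq/D)$ for large $c_0$. All the integers in this proof have $O(\log D)$ bits.

\emph{(iii) Decoding.} Fix one band on each side. A \emph{pattern} is a string $\pi\in(\Omega\cup\{\wild\})^\lambda$. Let $\val(\pi)$ be the sum of $F[\omega]F'[\omega]$ over all $\omega$ obtained by replacing each $\wild$ by a letter of $\Omega$.

Let $x$ be in block $\alpha$ and $y$ in block $\beta$, and put $Q=Q(\alpha,\beta)$. Let their names be $(u_{r_l})_{l\notin Q}$ and $(v_{s_l})_{l\notin Q}$. Their pattern $\pi$ has $\pi_l=\wild$ for $l\in Q$ and $\pi_l=(r_l,s_l)$ otherwise. Then
\[
\val(\pi)=\sum_{\xi,\zeta}X[\xi]\,Y[\zeta]\ \prod_{l\in Q}\Bigl(\sum_{\omega\in\Omega}f_\omega[\xi_l]f'_\omega[\zeta_l]\Bigr)\prod_{l\notin Q}f_{\pi_l}[\xi_l]f'_{\pi_l}[\zeta_l].
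\]
By~\eqref{eq:sch}, the factor for $l\in Q$ is 1 if $\xi_l$ and $\zeta_l$ are inner variables with equal subscripts, and is 0 otherwise. Nonzero entries of $X$ and $Y$ have exactly $\mu$ inner letters. So in a nonzero term, both strings are inner on $Q$ and outer elsewhere. The factors outside $Q$ then force the outer letters to be the names of $x$ and $y$. Hence $\val(\pi)=\langle x,y\rangle$.

\emph{(iv) The table.} Call a pattern \emph{light} if at most $\mu-\tau$ of its letters are $*$ or $\wild$. For each pair of bands, store the values of all light patterns in a trie. A pattern without $\wild$ needs one multiplication. The value of any other light pattern is a sum of ten values, obtained by replacing one $\wild$, and these ten patterns are light. So each entry takes $O(\lambda)$ time.

Let $U_j=\binom\lambda j9^{\lambda-j}$. For $1\le j\le\mu$,
\[
\frac{U_{j-1}}{U_j}=\frac{9j}{\lambda-j+1}\le\frac{9\mu}{\lambda-\mu}=2^{-240}.
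\]
The number of light patterns is therefore
\[
\sum_{j\le\mu-\tau}2^jU_j\ \le\ 2^\mu\cdot2\cdot2^{-240\tau}\,U_\mu\ =\ 2\cdot8^{-\mu}\,U_\mu.
\]
A pair of bands contains $M^2\,9^{\lambda-\mu}\ge U_\mu/4$ pairs of vectors. All the tables together thus take $O(pq\lambda/8^\mu)=O(pq/D)$ time.

\emph{(v) Queries.} Start with the pattern of $x$ and $y$. If the current pattern is light, look it up. If it is not light and has no $\wild$, multiply two stored encodings. Otherwise, replace its leftmost $\wild$ in all ten ways and recurse.

A pattern becomes light as soon as $\tau$ replacements have used letters of $\Sigma$. A leaf of the recursion is determined by the positions that received such letters, and by those letters. The number of leaves is at most
\[
\sum_{j\le\tau}\binom\mu j9^j\le(540e)^{\mu/60}\le4^{\mu/10}=O(D^{1/10}).
\]
The depth is at most $\mu$, and each node of the recursion takes $O(\lambda)$ time.
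\end{proof}

\subsection{From Inner Products to Real Weights}

\begin{proof}[Proof of Lemma~\ref{lem:maxplus}]
Take $c=5c_0+8$. For a query $(i,v)$, say that $a$ \emph{beats} $b$ if $A[i,a]-B[v,a]>A[i,b]-B[v,b]$. Equivalently,
\[
A[i,a]-A[i,b]\ >\ B[v,a]-B[v,b].
\]
For each ordered pair $(a,b)$, sort the $p$ left-hand sides together with the $q$ right-hand sides, putting left-hand sides first in case of a tie. Then $a$ beats $b$ exactly when $i$ comes after $v$ in this list. Cut the list into $L^4$ consecutive segments, each containing at most $2p/L^4$ left-hand sides. Let $\phi_{ab}(i)$ and $\psi_{ab}(v)$ be the numbers of the segments containing $i$ and $v$.

Call $(i,v)$ \emph{unresolved} if $\phi_{ab}(i)=\psi_{ab}(v)$ for some $(a,b)$. Each list contributes at most $2pq/L^4$ such queries, so there are at most $2pq/L^2$. Enumerate them from the segments, answer each by scanning all $L$ indices, and store the answers in a search tree. This takes $\Ot(pq/L)$ time.

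For any other query, $a$ beats $b$ exactly when $\phi_{ab}(i)>\psi_{ab}(v)$. For $I\subseteq[L]$, the number of indices in $I$ that beat $b$ is then
\[
\sum_{a\in[L]}\ \sum_{r\in[L^4]}\mathbf 1[\,a\in I\text{ and }\phi_{ab}(i)>r\,]\cdot\mathbf 1[\,\psi_{ab}(v)=r\,].
\]
For fixed $b$ and $I$, this is an inner product of dimension $D=L^5$ between a vector depending only on $i$ and a vector depending only on $v$.

Apply Lemma~\ref{lem:thin} for every $b$ and every dyadic interval $I\subseteq[L]$. There are fewer than $2L^2$ instances. Writing down their vectors takes $O((p+q)L^7)=O(pq/L)$ time, and preprocessing them takes $O(pq/L^3)$ time. Each count is now available in $\Ot(\sqrt L)$ time.

To answer a query that is not in the search tree, start with $b=1$. If no index beats $b$, return $b$. Otherwise, descend through the dyadic intervals, choosing each child with probability proportional to its count. This uses $O(\log L)$ counts and selects a uniformly random index that beats $b$. Replace $b$ by that index and repeat.

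If $j$ indices beat the old $b$, then in expectation at most $(j-1)/2$ beat the new one. The expected number of rounds is therefore $O(\log L)$, and the expected time is $\Ot(\sqrt L)$.
\end{proof}

\appendix
\section{Appendix: Definitions of Graph Problems}

\subparagraph*{APSP.} Compute the distance $d_G(u,v)$ for all $u,v\in V$, with a representation of the shortest paths. An implicit solution is a data structure that supplies these on request.

\subparagraph*{MWC.} Compute the least weight of a directed cycle in $G$.

\subparagraph*{2-SiSP.} Given $s$ and $t$, compute the least weight of a simple $s$-$t$ path that differs from a fixed shortest one.

\subparagraph*{Eccentricities and Diameter.} The eccentricity of $u$ is $\max_v d_G(u,v)$. The first problem asks for every eccentricity, and the second for the largest.

\end{document}
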